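\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem*{Definition}{Definition}
\newtheorem{Example}[Theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\mR}{\mathbb{R}}
\newcommand{\mC}{\mathbb{C}}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\pre}{p_{\mathrm{re}}}
\newcommand{\pim}{p_{\mathrm{im}}}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\newcommand{\step}[2]{\medskip\noindent{\it Step #1.} #2\par\smallskip}

\begin{document}

\title{The Calder\'on problem for real principal type operators}
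\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Cauchy data set determines a real principal type differential operator, including its principal symbol and all lower order terms, up to a change of variables and multiplication by functions. The result holds in any region foliated by suitable strongly pseudoconvex hypersurfaces. It applies to operators with generic principal symbol that are either strictly hyperbolic of order at least three, or of ultrahyperbolic type. The coefficients are only assumed to be smooth, they may depend on all variables, and no smallness is required. The proof does not invert a ray transform. It is based on products of two exponentially weighted wave packets that cross at a point.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and main results}

\subsection{Motivation}

Let $M$ be a compact $n$-dimensional manifold with smooth boundary. Let $P$ be a differential operator of order $m$ on $M$ with smooth complex coefficients and real principal symbol $p$. It is of \emph{real principal type} if no null bicharacteristic is trapped in $M$. The boundary measurements for $P$ are encoded by the Cauchy data set
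\[
C_P=\{(u,\nabla u,\ldots,\nabla^{m-1}u)|_{\p M}\,;\,u\in H^m(M),\ Pu=0\},
\]
and the inverse problem is to find $P$ from $C_P$.

Oksanen, Salo, Stefanov and Uhlmann \cite{OSSU} began the study of this problem for general real principal type operators. They showed that $C_P$ determines the scattering relation and certain bicharacteristic ray transforms, and they gave boundary determination results. The recovery of smooth coefficients of a linear operator in the interior was left open. They asked what can be found from the scattering relation and the ray transforms, and whether one can use the smooth part of the data.

There are obstacles on the route through singularities. For general Hamiltonians the scattering relation determines the characteristic set only up to a transformation of phase space \cite{ES}. For a hyperbolic operator no ray is conormal to a timelike covector, so the ray transform is not elliptic. In this article we go directly from $C_P$ to $P$.

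\subsection{Assumptions}

If $\Psi$ is a diffeomorphism, define $\Psi^*P$ by $(\Psi^*P)(u\circ\Psi)=(Pu)\circ\Psi$. A \emph{gauge transformation} replaces $P$ by $a(\Psi^*P)b$, where $a,b$ are smooth nonvanishing functions and $ab$ is real. It is \emph{trivial} on a set where $\Psi=\mathrm{Id}$ and $a=b=1$. Gauge transformations of $M$ that are trivial to infinite order on $\p M$ preserve $C_P$.

Our first assumption concerns the principal symbol in one fiber. We write $\p_\omega p=\sum\omega_j\p_{\zeta_j}p$.

\begin{Definition}
A real homogeneous polynomial $p$ of degree $m\ge2$ on $\mR^n$ is \emph{nondegenerate} if $dp\ne0$ in $\mC^n\setminus0$, and if the ideal $(p,\p_\omega p)\subset\mC[\zeta]$ is prime for each $\omega\in\mC^n\setminus0$.
\end{Definition}

\begin{Proposition}\label{prop_generic}
Nondegeneracy is an open condition. It is a dense condition if $n\ge5$ and $m\ge2$, or if $n=4$ and $m\ge4$. For $n\geq5$ every nonsingular quadratic form is nondegenerate.
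\end{Proposition}

The second assumption is H\"ormander's condition for unique continuation \cite[Section 28.3]{H85}. Let $\rho$ be a real function with $d\rho\neq0$, and put $p_\tau=p(x,\xi+i\tau d\rho)$. The level surface of $\rho$ is \emph{strongly pseudoconvex} at $x$ if
\begin{align*}
H_p^2\rho&>0&&\text{when }p=H_p\rho=0,\ \xi\ne0,\\
\{\overline{p_\tau},p_\tau\}/2i\tau&>0&&\text{when }p_\tau=\{p_\tau,\rho\}=0,\ \tau>0.
\end{align*}
A null covector with $H_p\rho=0$ is called \emph{glancing}.

The third assumption guarantees a sufficient supply of real rays. With $\nu=d\rho(x)$, we require one of the following at $x$.
\begin{itemize}
\item[(H)] The order is $m\ge3$, and $P$ is strictly hyperbolic on $M$ with respect to the level surfaces of some function. Moreover $p(x,\nu)\ne0$ and $\nu\notin\pm\Gamma$, where $\Gamma\subset T_x^*M$ is the hyperbolicity cone. Thus the level surface of $\rho$ is timelike.
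\item[(U)] For each $\eta\in T_x^*M$ not parallel to $\nu$, the polynomials $p$, $\p_\nu p$ and $\p_\eta p$ on $T_x^*M$ have a common real zero at which their differentials are linearly independent.
\end{itemize}
Condition (U) says that every covector is conormal to some glancing ray, in a stable way. It is typical of ultrahyperbolic operators.

These three assumptions will be imposed on only one of the two operators being compared. The other one needs the following weak property.

\begin{Definition}
$P$ is \emph{nonreturning} at $x$ if $T_x^*M$ is spanned by null covectors $\xi$ such that $\p_\xi p(x,\xi)\ne0$ and the maximal bicharacteristic through $(x,\xi)$ passes over $x$ only once.
\end{Definition}

Every strictly hyperbolic operator of order $m\geq2$ is nonreturning at all points, since the time function is strictly monotone along its rays.

\subsection{Determining the operator}

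\begin{Theorem}\label{thm_main}
Let $n\ge4$. Let $P_1,P_2$ be real principal type operators of order $m\ge2$ on $M$ that agree to infinite order on $\p M$, and let $P_2$ be nonreturning at all points. Let $\rho\in C^\infty(M,\mR)$. Assume that at each point of $\{\rho\ge0\}$ one has $d\rho\ne0$, the principal symbol of $P_1$ is nondegenerate, the level surface of $\rho$ is strongly pseudoconvex for $P_1$, and {\rm(H)} or {\rm(U)} holds for $P_1$. If
\[
C_{P_1}=C_{P_2},
\]
then there are an embedding $\Psi:\Omega\to M$ of $\Omega=\{\rho>0\}$ and smooth nonvanishing functions $a,b$ on $\Omega$ such that
\[
P_1=a(\Psi^*P_2)b\quad\text{in }\Omega.
\]
This gauge transformation is trivial to infinite order on $\Omega\cap\p M$. If $\Omega=M$, then $\Psi$ is a diffeomorphism of $M$.
\end{Theorem}

There is no condition on conjugate points, on the size of the coefficients, or on the distance between $P_1$ and $P_2$. The agreement on $\p M$ is assumed as in \cite[Theorem 1.1]{OSSU}. The next statement is a consequence in which no foliation appears.

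\begin{Theorem}\label{thm_semiglobal}
Let $M\subset\mR^n$, $n\ge4$, be a compact domain with smooth boundary. Let $p$ be a nondegenerate polynomial that is strictly hyperbolic of degree $m\ge3$, or satisfies {\rm(U)} for some $\nu\neq0$. There is $\eps>0$ with the following property. Let $P_1,P_2$ be real principal type operators of order $m$ that agree to infinite order on $\p M$, with $P_2$ nonreturning at all points. If the principal coefficients of $P_1$ are $\eps$-close to those of $p$ in $C^1(M)$, then $C_{P_1}=C_{P_2}$ if and only if $P_1$ and $P_2$ are related by a gauge transformation of $M$ that is trivial to infinite order on $\p M$.
\end{Theorem}

\subsection{Special cases}

\begin{Example}
(Waves with several speeds) Strict hyperbolicity is an open condition. Hence generic strictly hyperbolic polynomials of any degree $m\ge3$ are nondegenerate in $1+4$ or more dimensions, and the same holds for $m\ge4$ in $1+3$ dimensions. For such symbols Theorem \ref{thm_main} determines all coefficients, with arbitrary smooth dependence on time and space. The competitor $P_2$ may be any strictly hyperbolic operator.
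\end{Example}

\begin{Example}
(Ultrahyperbolic operators) Let $p$ be a nonsingular quadratic form with $p(\nu)\neq0$, having at least two positive and two negative eigenvalues on $\nu^\perp$. For $0\ne\eta\in\nu^\perp$ there is a null vector orthogonal to $\nu,\eta$ and not parallel to $\eta$. Thus (U) holds. It then also holds for products of $p$ with elliptic polynomials and for their perturbations, which gives examples of every even order.

In particular, let $P_j$ be the Laplacians of pseudo-Riemannian metrics $g_j$, satisfying the hypotheses of Theorem \ref{thm_main}. The proof gives $u_2\circ\Psi=bu_1$ for solutions with the same Cauchy data, so $b=1$. Comparing the second and first order terms gives $\Psi^*g_2=ag_1$ and $da=0$. Hence $\Psi$ is an isometry.
\end{Example}

\begin{Example}
(Local determination) Let $\rho_0$ define $\p M$ and be negative in the interior. Suppose that the pointwise hypotheses hold for $\rho_0$ at $x_0\in\p M$. Then the theorem applies to $\rho=\rho_0-\eps\abs{x-x_0}^2+\eps'$, with $\eps'\ll\eps\ll1$ and $\rho$ extended as a negative function. It determines the operator near $x_0$.
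\end{Example}

\subsection{Methods}

The main step is local. Suppose that $Q=P_1-P_2$ vanishes in $\{\rho>r\}$ but not near a point $x_0$ with $\rho(x_0)=r$. We multiply the coefficients of $Q$ by a Carleman weight $e^{\sigma\phi}$, remove a linearized gauge term, and select a point $(x,\eta)$ in phase space where the rest is largest.

Next we split the complex frequency $\eta-i\sigma d\phi$ as a sum $\zeta_1+\zeta_2$ of two characteristic covectors. The associated wave packets $v_1,v_2$ cross transversally, and the equality of Cauchy data makes $\int(Qv_1)v_2$ negligible to all orders. For hyperbolic operators and timelike $\eta$, this is a reflection of one wave into another. A smooth perturbation produces no singularity by such a reflection, so here we are using the smooth part of the data.

After rescaling we obtain a polynomial of degree at most $m$ that vanishes on a piece of the variety $\{p(\zeta)=p(\zeta-\omega)=0\}$. Nondegeneracy forces this polynomial to be a gauge term, and this is a contradiction. The nonlinearity of the problem is handled by a careful choice of $\sigma$ (Lemma \ref{lemma_select}).

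\subsection{Previous literature and outlook}

For general operators, the closest results are those of \cite{OSSU}, the support theorem for analytic bicharacteristic ray transforms in \cite{MST}, and the phase space rigidity results in \cite{ES}. Lower order perturbations of operators with a fixed constant principal part were treated for example in \cite{Is,KLU}. We know of no earlier theorem that determines a smooth variable principal part of a hyperbolic operator of order $m\ge3$, or of an ultrahyperbolic operator, from its Cauchy data.

More is known for the Laplace and wave operators. Uniqueness in the smooth anisotropic Calder\'on problem appears in the recent preprint \cite{OAI}. In the Lorentzian case, \cite{AFO} recovers a potential under curvature bounds, and \cite{ORS} recovers metrics close to the Minkowski metric. Theorem \ref{thm_semiglobal} is a counterpart of the latter result. Counterexamples on infinite cylinders are given in \cite{OS}.

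Several ideas below come from earlier work. Layer stripping with exponential weights follows \cite{UV,SUV}, and complex sums of two characteristic frequencies were used for a local problem in \cite{DKSU}. Our wave packets are Gaussian beams \cite{Ra} and H\"ormander's quasimodes from the theory of nonsolvability \cite[Chapter VI]{H63}. Fixing the gauge by solutions of the eikonal equation appears in \cite{ORS}. Interpolation was used to control quadratic errors in \cite{SU}, and identifying points by values of solutions is the method of \cite{LLS}. Irreducibility of characteristic varieties was exploited in \cite{HILV}.

Our theorem does not cover the second order wave operator. In that case a real null frequency has no splitting into two transversal real rays, and Proposition \ref{prop_split} fails. We also make no claim for $n\le3$, for $(n,m)=(4,3)$, or for hyperbolic operators when only lateral data with zero initial values are given.

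Section \ref{sec_prel} contains preliminaries, Section \ref{sec_split} the algebraic arguments, and Section \ref{sec_quasi} the quasimodes. The local result is proved in Section \ref{sec_local} and the main theorems in Section \ref{sec_global}. Two auxiliary proofs are in the appendix.

\section{Preliminaries}\label{sec_prel}

We work under the hypotheses of Theorem \ref{thm_main}. Extend $P_1,P_2,\rho$ to an open manifold containing $M$, with $P_1=P_2$ outside $M$. Let $M'$ be a compact manifold with smooth boundary containing $M$ in its interior. We take $M'$ so close to $M$ that the following hold.
\begin{itemize}
\item Both operators are of real principal type on $M'$. Every distribution supported in $M'$ and annihilated by $P_2$ is supported in $M$. See the proof of \cite[Theorem 26.1.7]{H85}.
\item The hypotheses on $P_1$ and $\rho$, which are open conditions, hold on $M'$.
\item $P_2$ is nonreturning at points of $M$ when the bicharacteristics are taken in $M'$.
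\end{itemize}
For the last item, extend a nonreturning ray slightly so that its ends lie outside $M$. Nearby rays also pass only once over their starting points, and compactness of $M$ gives the claim.

We write $D=-i\p$, and $P^t$ is the transpose with respect to a smooth positive density. Any such density may be used. The constants $c,C>0$ and the exponent $K$ may change from line to line.

\subsection*{Real principal type operators}

We will use the following facts from \cite[Proposition 2.2]{OSSU} and \cite[Theorem 26.1.7]{H85}.

\begin{Proposition}\label{prop_solv}
Let $P$ be of real principal type on $M'$ and let $t\in\mR$.
\begin{enumerate}
\item[(a)] The space $N(P)$ of distributions supported in $M'$ and annihilated by $P$ is finite dimensional and consists of smooth functions.
\item[(b)] If $z$ is supported in $M'$ and $Pz\in H^t$, then $z\in H^{t+m-1}$. After subtracting an element of $N(P)$, one has $\norm z_{H^{t+m-1}}\le C\norm{Pz}_{H^t}$.
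\item[(c)] If $g\in H^t(M')$ annihilates $N(P^t)$, then $Pu=g$ has a solution with $\norm u_{H^{t+m-1}(M')}\le C\norm g_{H^t(M')}$. If $g$ is smooth, there is a smooth solution.
\end{enumerate}
\end{Proposition}

Functions of the form $g=Pv$ always annihilate $N(P^t)$. By the open mapping theorem, the smooth solution in (c) can be chosen with $\norm u_{C^1}\le C\norm g_{C^l}$ for some fixed $l$.

\begin{Lemma}\label{lemma_ray}
Let $x$ be an interior point of $M'$. Let $\gamma$ be a maximal null bicharacteristic of $P$ in $M'$ that passes over $x$ only once, at a covector $\xi$ with $\p_\xi p\ne0$. There are smooth solutions of $Pu_h=0$ in $M'$ such that, as $h\to0$,
\[
u_h(x)=1,\qquad h\,du_h(x)\to i\xi,\qquad u_h(y)\to0
\]
for each interior point $y$ outside the projection of $\gamma$. Consequently, if $P$ is nonreturning at $x$, then the $1$-jets at $x$ of smooth solutions fill $\mC^{1+n}$.
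\end{Lemma}

\begin{proof}
Take the quasimode $v_h$ of \cite[Theorem 3.1]{OSSU} for a slight extension of $\gamma$. It is $O(h^\infty)$ away from the projection of this extension, and $Pv_h=O(h^\infty)$ in $C^\infty(M')$. By \cite[Lemma 3.6]{OSSU}, $v_h(x)=c_0h^{1/2}+O(h^{3/2})$ with $c_0\neq0$. The same stationary phase computation gives $hDv_h(x)=(\xi+O(h))v_h(x)$. Correct $v_h$ by Proposition \ref{prop_solv} and normalize. Finally, a linear relation $c'u(x)+c''\cdot du(x)=0$ for all solutions forces $c''\cdot\xi=0$ for a spanning set of $\xi$. Hence $c''=0$ and then $c'=0$.
\end{proof}

\subsection*{Carleman estimates}

For a real function $\phi$ write $p(x,\xi+i\tau d\phi)=\pre+i\tau\pim$, with real polynomials $\pre,\pim$ in $(\xi,\tau)$. We call $\phi$ a \emph{Carleman weight} on a compact set if there $d\phi\ne0$ and
\begin{equation}\label{bracket}
\{\pre,\pim\}>0\quad\text{when }\pre=\pim=0,\ (\xi,\tau)\ne0.
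\end{equation}
This is stable under $C^2$-small changes of $\phi$. At $\tau=0$ it says that $H_p^2\phi>0$ when $p=H_p\phi=0$. For large $A$, the function $e^{A\rho}$ is a Carleman weight for $P_1$ on $M'\cap\{\rho\ge0\}$ \cite[Proposition 28.3.3]{H85}.

\begin{Lemma}\label{lemma_carleman}
Let $\phi$ be a Carleman weight on a compact set, and let $t\in\mR$. For large $\tau$ and for $z\in H^{t+m}$ supported in this set,
\[
\norm{e^{\tau\phi}z}_{H^{t+m-1}}\le C\tau^K\norm{e^{\tau\phi}Pz}_{H^t}.
\]
The constants are uniform for $\phi$ in a $C^2$-small, $C^\infty$-bounded family.
\end{Lemma}

\begin{proof}
Let $\norm\cdot_{t,\tau}$ be the Sobolev norm with weight $(\abs\xi+\tau)^t$. We claim that
\[
\tau^{1/2}\norm{e^{\tau\phi}z}_{t+m-1,\tau}\le C\norm{e^{\tau\phi}Pz}_{t,\tau}.
\]
For $t=0$ this is \cite[Theorem 28.2.3]{H85}. It follows by expanding the square on the right and applying G\aa rding's inequality to
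\[
\{\pre,\pim\}+C\big((\abs\xi+\tau)^{-2}\pre^2+\pim^2\big)\ge c(\abs\xi+\tau)^{2m-2},
\]
and this shows the uniformity. Commutators with a partition of unity, and with a properly supported elliptic operator of order $t$, lose one order. They are absorbed thanks to the factor $\tau^{1/2}$. This gives the claim for all $t$.
\end{proof}

\begin{Lemma}\label{lemma_weighted}
Let $r>0$, and let $\phi$ be a Carleman weight for $P=P_1$ on $M'\cap\{\rho\ge0\}$ that is negative on $M'\cap\{\rho\le2r/3\}$. There is $c_1>0$ such that the following holds for each $l$ and all large $\tau$. If $v$ is smooth and supported in $\{\rho>2r/3\}$ and in the interior of $M'$, then there is a solution of $Pu=0$ in $M'$ of the form
\[
u=v+e^{\tau\phi}R'+e^{-c_1\tau}R'',\qquad\norm{R'}_{H^l}+\norm{R''}_{H^l}\le C\tau^K\norm{e^{-\tau\phi}Pv}_{H^l}.
\]
The constants are uniform as in Lemma \ref{lemma_carleman}.
\end{Lemma}

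\begin{proof}
Let $\chi$ be a function of $\rho$ equal to $1$ for $\rho\ge2r/3$ and to $0$ for $\rho\le r/3$. Let $z$ be smooth and supported in $M'$. Subtracting an element of $N(P^t)$ from $z$ changes neither $P^tz$ nor $\int(Pv)z$, so we may assume the estimate in Proposition \ref{prop_solv}(b). Lemma \ref{lemma_carleman} for $P^t$ and $\chi z$ gives
\[
\Big|\int(Pv)z\Big|\le C\tau^K\norm{e^{-\tau\phi}Pv}_{H^l}\big(\norm{e^{\tau\phi}\chi P^tz}_{H^{-l}}+e^{-c_1\tau}\norm{P^tz}_{H^{-l}}\big),
\]
since $\phi\le-2c_1$ near $M'\cap\supp d\chi$. Now apply the Hahn--Banach theorem in $H^{-l}\oplus H^{-l}$.
\end{proof}

\section{Pairs of characteristic covectors}\label{sec_split}

In this section $p$ is a nondegenerate polynomial on $\mR^n$, $n\ge4$. Since $dp\ne0$ away from $0$, it is irreducible, and $\p_\omega p\not\equiv0$ for $\omega\ne0$. Any nonempty open piece of its real zero set in $\mR^n\setminus0$ is Zariski dense in the complex zero set. For $\omega\in\mC^n\setminus0$ put
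\begin{align*}
X_\omega&=\{\zeta\in\mC^n\,;\,p(\zeta)=p(\zeta-\omega)=0\},\\
J_\omega&=\{\ell(\zeta)(p(\zeta-\omega)-p(\zeta))+hp(\zeta)\,;\,\ell\text{ affine},\ h\in\mC\}.
\end{align*}

\begin{Lemma}\label{lemma_ideal}
An element of $J_\omega$ determines $\ell$ and $h$ uniquely. A polynomial of degree at most $m$ that vanishes on a nonempty open subset of $X_\omega$ belongs to $J_\omega$.
\end{Lemma}

\begin{proof}
The leading forms of $p$ and $p_\omega=p(\,\cdot-\omega)-p$ are $p$ and $-\p_\omega p$. They are coprime, which gives the first claim. Consider an element $A_1p+A_2p_\omega$ of the ideal $I=(p,p_\omega)$. If its top order terms cancel, then coprimality lets us lower the degrees of $A_1,A_2$ by adding a multiple of $(p_\omega,-p)$. Thus each element of $I$ has a representation without cancellation.

It follows that the elements of $I$ of degree at most $m$ form $J_\omega$. It also follows that the ideal of leading forms of $I$ is $(p,\p_\omega p)$. This is prime, so $I$ is prime. Hence $X_\omega$ is irreducible with ideal $I$.
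\end{proof}

We recall some facts on strictly hyperbolic polynomials \cite[Section 8.7]{H85}. The cone $\Gamma$ is convex, $\overline\Gamma$ contains no line, and $p$ is strictly hyperbolic with respect to each covector in $\Gamma$. The set $\Sigma=\p\Gamma\setminus0$ is a connected component of the real zero set of $p$ in $\mR^n\setminus0$. At any real zero $\xi\ne0$ the linear form $dp(\xi)$ does not vanish on $\Gamma$, so it lies in $\pm\Gamma^*$, where $\Gamma^*$ is the dual cone. Each nonzero element of $\p\Gamma^*$ is a multiple of $dp(\xi)$ for some $\xi\in\Sigma$. We also need the known fact that $\Sigma$ is curved, which is proved in the appendix.

\begin{Lemma}\label{lemma_curv}
Let $\xi\in\Sigma$ and $\omega\in\mC^n\setminus\mC\xi$ with $\p_\omega p(\xi)=0$. Then $dp$ and $d\p_\omega p$ are linearly independent over $\mC$ at $\xi$.
\end{Lemma}

\begin{Proposition}\label{prop_split}
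Let $\nu\in\mR^n\setminus0$. Suppose that {\rm(U)} holds, or that $p$ is strictly hyperbolic with $m\ge3$, $p(\nu)\ne0$ and $\nu\notin\pm\Gamma$. Let $p_k\to p$ be real homogeneous polynomials of degree $m$. Let $\eta_k\to\eta$ and $\nu_k\to\nu$ be real, let $0<\sigma_k\to\sigma$, and assume that
\[
\omega_k=\eta_k+i\sigma_k\nu_k\to\omega\ne0.
\]
Given $\eps_0>0$, along a subsequence there are $\zeta_{j,k}\to\zeta_j$, $j=1,2$, such that
\[
p_k(\zeta_{1,k})=p_k(\zeta_{2,k})=0,\qquad\zeta_{1,k}+\zeta_{2,k}=\omega_k,
\]
the forms $dp(\zeta_1),dp(\zeta_2)$ are linearly independent, and one of the following holds:
\begin{enumerate}
\item[(i)] $\abs{\im\zeta_{1,k}-\sigma_k\nu_k/2}\le\eps_0\sigma_k$;
\item[(ii)] we are in the hyperbolic case, and $\zeta_{1,k}$ is real.
\end{enumerate}
\end{Proposition}

\begin{proof}
Let $L$ be the real span of $\eta$ and $\nu$.

\step{1}{If there is a real $\xi_0$ such that $p(\xi_0)=0$, $dp(\xi_0)$ vanishes on $L$, and $dp,d\p_\omega p$ are independent at $\xi_0$, then (i) can be achieved.}

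This covers the case (U). Consider the equations
\[
p'(\xi+h\omega')+p'(\xi-h\omega')=0,\qquad h^{-1}\big(p'(\xi+h\omega')-p'(\xi-h\omega')\big)=0
\]
for $(\omega',h,p')$ near $(\omega,0,p)$. They are polynomial with real coefficients and even in $h$. At $h=0$ they read $p'(\xi)=\p_{\omega'}p'(\xi)=0$. Fix all but two suitable coordinates of $\xi$ to be those of $\xi_0$. The implicit function theorem gives a holomorphic solution $\Xi(\omega',h^2,p')$ near $\xi_0$. For a small fixed $h>0$ put
\[
\zeta_{1,k}=\frac{\omega_k}2+\frac{\Xi(\omega_k,h^2,p_k)}{2h},\qquad\zeta_{2,k}=\omega_k-\zeta_{1,k}.
\]
The Jacobian of the system has rank two, so $dp(\zeta_1),dp(\zeta_2)$ are independent.

If $\sigma>0$, then $\im\Xi(\omega_k,h^2,p_k)=O(h^2)+o(1)$ as $k\to\infty$. If $\sigma=0$, then $\Xi$ is real for real arguments, and
\[
\im\Xi(\omega_k,h^2,p_k)=\sigma_k\big(\p_\nu\Xi(\omega,h^2,p)+o(1)\big).
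\]
Here $\p_\nu\Xi(\omega,h^2,p)=O(h^2)$, because $\Xi(\omega+t\nu,0,p)=\xi_0$ for small $t$. In both cases (i) holds if $h$ is small and $k$ is large.

\medskip
From now on $p$ is strictly hyperbolic. Note that $\nu\notin\pm\overline\Gamma$.

\step{2}{The case where $L\cap\Gamma=\emptyset$, and $\sigma>0$ or $\eta\in\mR\nu$.}

The annihilator of $L$ meets $\Gamma^*\setminus0$ and has dimension at least two. Hence it meets $\p\Gamma^*\setminus0$. So $dp(\xi_0)$ vanishes on $L$ for some $\xi_0\in\Sigma$. If $\omega\in\mC\xi_0$, then $\nu$ would be parallel to $\xi_0$, which is excluded. Thus Lemma \ref{lemma_curv} and Step 1 apply.

\step{3}{The case where $\sigma>0$ and $L\cap\Gamma\neq\emptyset$.}

Now $L$ is the plane spanned by $\re\omega$ and $\im\omega$. Since it meets $\Gamma$, we have $\p_\omega p(\xi)\neq0$ for all $\xi\in\Sigma$. Therefore $t\mapsto p(\omega-t\xi)$ has degree exactly $m-1$ for $\xi\in\Sigma$.

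On $L$, the polynomial $p$ is a constant times a product of $m$ distinct real linear forms $\ell$, which we take to be positive on $L\cap\Gamma$. In particular $p(\omega)\ne0$. Let $\xi^\pm\in\Sigma$ span the two edges of $L\cap\Gamma$, and let $\ell_\pm$ be the factor vanishing at $\xi^\pm$. The roots for $\xi=\xi^\pm$ are $\ell(\omega)/\ell(\xi^\pm)$, $\ell\ne\ell_\pm$. Their imaginary parts have the signs of the nonzero numbers $\ell(\nu)$. Since $\nu\notin\pm\overline\Gamma$, the numbers $\ell_+(\nu)$ and $\ell_-(\nu)$ have opposite signs. So the numbers of roots in the upper half-plane for $\xi^+$ and for $\xi^-$ are different.

Join $\xi^+$ to $\xi^-$ by a path in $\Sigma$, and perturb it to a path in the real zero set of $p_k$. For large $k$ the root counts of $p_k(\omega_k-t\xi)$ at the two ends still differ. Hence there is a real root $t_k$ at some point $\xi_k$ of the path. The numbers $\abs{t_k}$ are bounded above, and they are bounded below since $p(\omega)\ne0$. Take $\zeta_{1,k}=t_k\xi_k$ and pass to a subsequence. The limit $\zeta_2$ is not real, so $dp(\zeta_2)\neq0$. If $dp(\zeta_1)$ and $dp(\zeta_2)$ were parallel, Euler's identity would give $\p_\omega p(\zeta_1)=0$, which is false.

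\step{4}{The case where $\sigma=0$ and $\eta\notin\mR\nu$.}

The annihilator of $\nu$ meets the interior of $\Gamma^*$, so it is spanned by its intersection with $\p\Gamma^*$. Hence there is $\xi_0\in\Sigma$ with $\p_\nu p(\xi_0)=0$ and $\p_\eta p(\xi_0)\ne0$. The polynomial $t\mapsto p(\eta-t\xi_0)$ has degree $m-1$. Its roots are real, since $\xi_0$ is a limit of hyperbolic directions.

The roots are also simple. Indeed, let $\xi_1=\eta-t\xi_0$ be a zero of $p$ with $\p_{\xi_0}p(\xi_1)=0$. Then $dp(\xi_1)\in\pm\Gamma^*\setminus0$ supports $\Gamma$ at $\xi_0$, so it is parallel to $dp(\xi_0)$. Euler's identity gives $\p_\eta p(\xi_0)=0$, a contradiction.

Since $m\ge3$, some root $t$ is nonzero. Put $\zeta_2=t\xi_0$ and $\zeta_1=\eta-\zeta_2$. We look for $\zeta_{2,k}=\xi+i\sigma_k\nu_k$, with $\xi$ real and close to $\zeta_2$, solving
\[
\re p_k(\xi+i\sigma_k\nu_k)=0,\qquad\sigma_k^{-1}\im p_k(\xi+i\sigma_k\nu_k)=0,\qquad p_k(\eta_k-\xi)=0.
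\]
The limiting system is $p(\xi)=\p_\nu p(\xi)=p(\eta-\xi)=0$. At $\zeta_2$ the first two differentials are independent by Lemma \ref{lemma_curv}. They annihilate $\xi_0$, while the third one does not. The implicit function theorem gives (ii), and we also see that $dp(\zeta_1),dp(\zeta_2)$ are independent.
\end{proof}

\section{Quasimode construction}\label{sec_quasi}

Let $P$ be $P_1$ or $P_1^t$, and let $p$ be the principal symbol of $P_1$. We use coordinates centered at a point of $M$ where $p$ is nondegenerate. Consider sequences
\[
\lambda\to\infty,\qquad x_k\to0,\qquad\zeta_k\to\zeta_\infty\ne0,\qquad\theta=\tau\phi_k.
\]
Here $\lambda,\tau$ depend on $k$, and $\phi_k$ converges in $C^\infty$ to a function $\phi_\infty$ that is a Carleman weight near $0$. We assume that
\begin{equation}\label{compat}
p(x_k,\zeta_k)=0,\qquad\lambda\im\zeta_k=-d\theta(x_k).
\end{equation}
We also assume either that $\tau\le\lambda$ and $\log\lambda=o(\tau)$, or that $\tau=0$ and $P_1$ is strictly hyperbolic. Let $Z_k=\{\zeta\in\mC^n\,;\,p(x_k,\zeta)=0\}$. Derivatives in $\zeta$ are taken along $Z_k$, viewed as a real manifold.

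\begin{Proposition}\label{prop_quasi}
Along a subsequence there are functions
\[
v(x;\zeta)=e^{\theta(x_k)+i\lambda\Phi(x;\zeta)}\,\mathfrak a(x;\zeta)\chi_k(x),\qquad x\in M',\quad\zeta\in Z_k\text{ near }\zeta_k,
\]
with the following properties.
\begin{enumerate}
\item[(a)] $\Phi$ and $\mathfrak a$ are bounded in $C^\infty$ with respect to $(x,\zeta)$, uniformly in $k$. One has $\chi_k=1$ for $\abs{x-x_k}\le\lambda^{-1/3}$ and $\p^\alpha\chi_k=O(\lambda^{\abs\alpha/3})$. If $\tau>0$, then $\chi_k$ can be supported in any given neighborhood of $0$.
\item[(b)] At $x=x_k$ one has $\Phi=0$, $\mathfrak a=1$, $d\Phi=\zeta$ and $\Phi''=H_k(\zeta)$, where the $H_k$ are holomorphic and converge. The last two identities hold up to terms whose $\zeta$-derivatives of all orders at $\zeta_k$ are $O(\lambda^{-\infty})$.
\item[(c)] Let $G=\im\Phi(\,\cdot\,;\zeta_k)+(\theta-\theta(x_k))/\lambda$. On the part of $\supp\chi_k$ in a fixed neighborhood of $0$,
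\[
G(x)\ge c\dist(x,S_k)^2-C/\lambda.
\]
If $\zeta_\infty$ is not real, then $S_k=\{x_k\}$. Otherwise the $S_k$ are curves through $x_k$, bounded in $C^2$, whose tangents at $x_k$ converge to the direction $\p_\xi p(0,\zeta_\infty)$.
\item[(d)] If $v'$ is any $\zeta$-derivative of $v$ at $\zeta_k$, then for each $l$
\[
\norm{e^{-\theta}v'}_{C^l(M')}=O(\lambda^K),\qquad\norm{e^{-\theta}Pv'}_{C^l(M')}=O(\lambda^{-\infty}).
\]
\end{enumerate}
\end{Proposition}

\begin{proof}
Put $\epsilon=\tau/\lambda$ and $V=\p_\xi p(0,\zeta_\infty)\neq0$. Choose linear coordinates $(t,y)$ centered at $x_k$ with $dt(V)\ne0$. The tangential part $\zeta'$ of $\zeta$ is a holomorphic coordinate on $Z_k$. On $\{t=0\}$ we prescribe
\begin{equation}\label{initial}
\Phi=\zeta'\cdot y+\tfrac12H'y\cdot y,\qquad\mathfrak a=1,
\end{equation}
where $H'=i\,\mathrm{Id}$ if $\zeta_\infty$ is real. Let $H_k(\zeta)$ be the symmetric matrix with tangential block $H'$ such that $H_k\,\p_\xi p=-\p_xp$ at $(x_k,\zeta)$. The amplitude will be an asymptotic sum $\mathfrak a\sim\sum\lambda^{-j}\mathfrak a_j$. After passing to a subsequence, $\epsilon$ converges, and either $\epsilon\le\lambda^{-1/5}$ for all $k$ or $\epsilon>\lambda^{-1/5}$ for all $k$.

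\step{1}{Gaussian beams, when $\epsilon\to0$.}

In this case $\zeta_\infty$ is real. The imaginary part of the initial phase has its minimum at $y=-\im\zeta'$, where the differential is $\re\zeta'$. Lift this to a real null covector near $\zeta_\infty$, and let $\gamma_\zeta$ be the projection of its bicharacteristic.

The Gaussian beam construction (\cite{Ra}, \cite[Section 3]{OSSU}) gives $\Phi$ and $\mathfrak a_j$ with initial values \eqref{initial} that solve the eikonal and transport equations to infinite order on $\gamma_\zeta$. They are smooth in $(x,\zeta,x_k)$. The function $\im\Phi$ is constant and critical on $\gamma_\zeta$, with positive definite transversal Hessian. Since $\dist(x_k,\gamma_\zeta)=O(\abs{\im\zeta'})$, the errors in (b) vanish to infinite order on $\{\im\zeta'=0\}$.

If $\tau=0$, then $\zeta_k$ is real. By strict hyperbolicity the rays are embedded arcs. We construct the beam along the whole ray until it has left $M'$ at both ends, and cut it off to a thin tube. Then (a)--(d) are the standard properties of the beam.

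Let $\tau>0$ and $\zeta=\zeta_k$. By the Morse lemma with parameters there are coordinates $(t,w)$, in a fixed neighborhood of $0$, in which $\gamma_\zeta=\{w=0\}$ and $\im\Phi=\abs w^2/2+\mathrm{const}$. The point $x_k$ is $(0,w_k)$ with $w_k=O(\epsilon)$. Dividing the imaginary part of $p(x_k,\zeta_k)=0$ by $\epsilon$ and taking the limit gives $H_p\phi_\infty(0,\zeta_\infty)=0$. So $H_p^2\phi_\infty>0$ there by \eqref{bracket}, and $\p_t^2\phi_k\ge c$ in a fixed neighborhood. For small $\epsilon$ it follows that, in these coordinates,
\begin{equation}\label{hess}
G''\ge c(\epsilon\,dt^2+\abs{dw}^2).
\end{equation}
By \eqref{compat}, $G(x_k)=0$ and $dG(x_k)=O(\epsilon^\infty)$. Therefore
\[
G\ge c(\epsilon t^2+\abs{w-w_k}^2)-O(\epsilon^\infty).
\]

Suppose that $\epsilon\le\lambda^{-1/5}$, and let $\chi_k$ be a fixed cutoff equal to $1$ near $0$. Then (a)--(c) hold with $S_k=\{w=w_k\}$. The errors in the eikonal and transport equations, and their derivatives, are $O(\abs w^N)$ for all $N$, and
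\[
\abs w^Ne^{-\lambda G}\le C(\epsilon^N+\lambda^{-N/2}).
\]
The cutoff contributes $O(\lambda^Ke^{-c\tau})=O(\lambda^{-\infty})$. This proves (d).

\step{2}{Expansion at a point, when $\epsilon>\lambda^{-1/5}$.}

Since $dt(V)\ne0$, the eikonal and transport equations with data \eqref{initial} can be solved in formal power series at $x_k$. Borel summation with parameters gives $\Phi$ and $\mathfrak a$. Property (b) holds exactly, and $G(x_k)=0$, $dG(x_k)=0$.

If $\zeta_\infty$ is real, then $G''(x_k)$ differs by $O(\epsilon^\infty)$ from the Hessian in Step 1. So it satisfies \eqref{hess}, and we let $S_k$ be the tangent line of $\{w=w_k\}$.

If $\zeta_\infty$ is not real, then $\epsilon\to\epsilon_\infty>0$, and we still have to choose $H'$. Put $V_1=-\p_xp(0,\zeta_\infty)+i\epsilon_\infty\phi_\infty''(0)V$. A direct computation and \eqref{bracket} give
\[
\im(V_1\cdot\overline V)=\epsilon_\infty\{\pre,\pim\}(0,\re\zeta_\infty,\epsilon_\infty)>0.
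\]
For any $V,V_1$ with $\im(V_1\cdot\overline V)>0$ there is a symmetric matrix $T$ with $TV=V_1$ and $\im T>0$ \cite[Lemma 6.1.4]{H63}. Let $H'$ be the tangential block of $T-i\epsilon_\infty\phi_\infty''(0)$. Then $H_k(\zeta_k)$ converges to the latter matrix, and $G''(x_k)\to\im T>0$.

In both cases
\[
G\ge c\big(\epsilon\abs{x-x_k}^2+\dist(x,S_k)^2\big)-C\abs{x-x_k}^3.
\]
Let $\chi_k$ cut off to $\abs{x-x_k}\le2\lambda^{-1/3}$. There the cubic term is $O(1/\lambda)$, and the errors in the equations are $O(\lambda^{-\infty})$. On $\supp d\chi_k$ we have $\lambda G\ge c\lambda^{2/15}-C$. This proves (c) and (d).
\end{proof}

\section{Local determination}\label{sec_local}

Write $P=P_1$, denote its principal symbol by $p$, and fix $l_0=m+n+2$.

\begin{Theorem}\label{thm_local}
Let $x_0\in M$ with $r=\rho(x_0)>0$. Let $\tilde P$ be an operator of order $m$ with real principal symbol in a neighborhood $U$ of $x_0$, such that $\tilde P=P$ in $U\cap\{\rho>r\}$. Suppose that for each $\delta>0$ there is $C_\delta$ with the following property. For every solution $u\in C^{l_0}(M')$ of $Pu=0$ there is a solution $\tilde u\in C^{m+1}(U)$ of $\tilde P\tilde u=0$ such that
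\begin{equation}\label{transfer}
\tilde u=u\ \text{ in }U\cap\{\rho>r\},\qquad\norm{\tilde u-u}_{C^{m+1}(U)}\le C_\delta\norm u_{C^{l_0}(\{\rho\le r+\delta\})}.
\end{equation}
Then, near $x_0$, $P$ is obtained from $\tilde P$ by a gauge transformation that is trivial in $\{\rho>r\}$.
\end{Theorem}

The following lemma selects the Carleman parameter. Its first estimate will limit the frequencies that have to be considered. The second one will control the quadratic error.

\begin{Lemma}\label{lemma_select}
Let $q$ be a smooth compactly supported vector valued function on $\mR^n$ with $0\in\supp q$. Let $\phi$ be smooth, with $\phi(0)=0$ and $\phi\le0$ on $\supp q$. Assume that $\abs q\le C_N\abs\phi^N$ for all $N$, and put $W(\sigma)=\norm{e^{\sigma\phi}q}_{L^\infty}$. Then $\log W(\sigma)=o(\sigma)$. Moreover, there are sequences $\sigma\to\infty$ and $\Lambda$, with $\log\sigma=o(\Lambda)$ and $\Lambda=o(\sigma)$, such that for every $l$
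\begin{gather}
\norm{e^{\sigma\phi}q}_{C^l}\le C_l\,\sigma^le^{\Lambda}W(\sigma),\label{sel1}\\
\norm{e^{\sigma\phi/4}q}_{C^l}\norm{e^{3\sigma\phi/4}q}_{C^l}\le C_l\,\sigma^{2l}e^{-\Lambda/4}W(\sigma).\label{sel2}
\end{gather}
\end{Lemma}

\begin{proof}
Let $g(t)=-t^{-1}\log W(t)$. Since $0\in\supp q$, we have $g(t)\to0$. Since $W(t)=O(t^{-\infty})$, we have $tg(t)/\log t\to\infty$.

Fix $\kappa>1$ and let $t\geq1$. The functions $y\mapsto q(x+y/t)$ are bounded in $C^N$ for every $N$. Interpolation on the unit ball gives
\[
\abs{\p^\alpha q(x)}\le Ct^{\abs\alpha}\Big(\sup_{\abs{x'-x}\le1/t}\abs{q(x')}\Big)^{1/\kappa}\le Ct^{\abs\alpha}e^{-t\phi(x)}W(\kappa t)^{1/\kappa}.
\]
Hence
\begin{equation}\label{interp}
\norm{e^{t\phi}q}_{C^l}\le Ct^le^{-tg(\kappa t)}.
\end{equation}

Put $d_j=g(2^{j-1})-g(2^j)$. Then $d_j\to0$ and $\sum_{i>j}d_i=g(2^j)$. The numbers $2^jd_j/j$ are unbounded above, since otherwise $g(2^j)\le Cj2^{-j}$. Given $A>0$, choose a large $j_0$ with $2^{j_0}d_{j_0}/j_0\ge A$. Then choose $j\ge j_0$ at which $d_j$ is maximal among indices $\ge j_0$. We get $d_{j+1}\le d_j$ and $2^jd_j/j\ge A$. Set $\sigma=2^j$ and $\Lambda=2^jd_j$, and let $A\to\infty$.

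Estimate \eqref{sel1} follows from \eqref{interp} with $t=\sigma$ and $\kappa=2$. For \eqref{sel2} take $(t,\kappa)=(\sigma/4,2)$ and $(3\sigma/4,4/3)$, and note that
\[
\tfrac\sigma4g(\sigma/2)+\tfrac{3\sigma}4g(\sigma)=\sigma g(\sigma)+\tfrac\Lambda4.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_local}]
The hypotheses are preserved when we shrink $U$, or apply to $\tilde P$ a gauge transformation that is trivial in $\{\rho>r\}$.

\step{1}{Fixing the gauge.}

By Zariski density there is a basis $\xi^1,\ldots,\xi^n$ of real null covectors at $x_0$, none of which is glancing. For each $j$ solve the eikonal equations of $P$ and $\tilde P$ near $x_0$, with the same data on $\{\rho=r\}$ and with differential $\xi^j$ at $x_0$. The two solutions agree in $\{\rho\ge r\}$. This gives two coordinate systems. We pull back $\tilde P$ by the map that identifies them, and use these coordinates from now on, with $x_0=0$. The coefficients of $D_j^m$ now vanish for both operators. The vector fields
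\[
X_j=\p_\xi p(x,e_j)\cdot\p_x
\]
are transversal to $\{\rho=r\}$.

Choose $\abs{\alpha_0}=m$ such that the coefficient of $D^{\alpha_0}$ in $P$ is nonzero at $0$. Multiplying $\tilde P$ by a real function, we make the coefficients of $D^{\alpha_0}$ equal. Replacing $\tilde P$ by $e^{-h}\tilde Pe^h$ changes the coefficient of $D_1^{m-1}$ by $-i\tilde X_1h$, where $\tilde X_1$ is the analogue of $X_1$. By solving a transport equation with $h=0$ in $\{\rho\geq r\}$, we make these coefficients equal too. Thus, with $Q=P-\tilde P$,
\begin{equation}\label{gauge}
\text{the coefficients of $D_1^m,\ldots,D_n^m$, $D^{\alpha_0}$ and $D_1^{m-1}$ in $Q$ vanish.}
\end{equation}
We will prove that $Q=0$ near $0$. Suppose, to the contrary, that $0\in\supp Q$.

\step{2}{The weights.}

Extend the coordinates to smooth functions on $M'$. Let $d\ge0$ be a smooth function that vanishes only at $x_0$, and put
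\[
\phi=e^{A(\rho-r)}-1-\eps d.
\]
For large $A$ and small $\eps>0$, this is a Carleman weight for $P$ on $M'\cap\{\rho\ge0\}$. On $\{\rho\le r\}$ we have $\phi\le-\eps d$ and $\abs{\rho-r}\le C\abs\phi$. Shrink $U$ to a ball on whose closure $\phi$ is also a Carleman weight for $\tilde P$, $X_j\phi\neq0$, the coefficient of $D^{\alpha_0}$ is nonzero, and $p$ is nondegenerate.

Fix $\kappa\in C_c^\infty(U)$ equal to $1$ near $0$, and write $\kappa Q=\sum_{\abs\alpha\le m}q_\alpha D^\alpha$. Lemma \ref{lemma_select} applies to $q=(q_\alpha)$. From now on $\sigma$ runs through the resulting sequence, indexed by $k$. We put $q_\sigma=e^{\sigma\phi}q$ and $W=W(\sigma)$.

We will use the weights
\begin{equation}\label{weights}
\theta=\tau\phi+\mu\cdot x,\qquad\sigma/4\le\tau\le\sigma,\quad\abs\mu\le\eps_0\sigma.
\end{equation}
For small $\eps_0$, Lemma \ref{lemma_carleman} for $\tilde P$ and Lemma \ref{lemma_weighted} for $P$ apply uniformly to $\theta/\tau$. There is $c_0>0$, independent of small $\eps_0$, such that the factor $e^{-c_1\tau}$ in Lemma \ref{lemma_weighted} is at most $e^{-c_0\sigma}$, and
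\begin{equation}\label{far}
\theta\le-c_0\sigma\quad\text{on }\{\rho\le r\}\cap\supp d\kappa.
\end{equation}
We fix $\eps_0$ and $\delta$ so small that
\begin{equation}\label{near}
\theta\le c_0\sigma/2\quad\text{on }\{\rho\le r+\delta\}.
\end{equation}

\step{3}{Removing the linearized gauge.}

For $B=\sum_{j=1}^nB_jD_j+B_0$ and a function $h$, let
\[
\cG(B,h)=[P,B]+hP.
\]
This operator has order at most $m$, and we identify it with its vector of coefficients. Put $\cG_\sigma=e^{\sigma\phi}\cG e^{-\sigma\phi}$. We use pseudodifferential operators with parameter $\sigma$, whose symbols of order $t$ satisfy $\abs{\p_x^\alpha\p_\xi^{\alpha'}b}\le C(\abs\xi+\sigma)^{t-\abs{\alpha'}}$ (see \cite[Section 9]{Sh}).

The entries of $\cG_\sigma$ in row $\alpha$ have order $m+1-\abs\alpha$ for $B_1,\ldots,B_n$, and order $m-\abs\alpha$ for $B_0$ and $h$. With these Douglis--Nirenberg orders, the principal symbol at $(x,\xi)=(x,-\eta)$ is
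\[
(B,h)\mapsto\Big(\sum B_j\zeta_j+B_0\Big)\big(p(x,\zeta-\omega)-p(x,\zeta)\big)+hp(x,\zeta),\qquad\omega=\eta-i\sigma d\phi(x).
\]
Here coefficient vectors are written as polynomials in $\zeta$. By Lemma \ref{lemma_ideal} this symbol is injective. So $\cG_\sigma$ has a properly supported left parametrix $E$ in $U$. Define
\[
\Theta=Eq_\sigma,\qquad f=q_\sigma-\cG_\sigma\Theta,\qquad\Pi=\cG_\sigma E.
\]
Both $\Theta$ and $f$ are supported in a fixed compact subset of $U$. The $(\alpha,\alpha')$ entry of $\Pi$ has order $\abs{\alpha'}-\abs\alpha$, and the principal symbol of $\Pi$ is a projection onto $J_\omega$. Since $E\cG_\sigma-I$ has order $-\infty$,
\begin{equation}\label{pif}
\norm{\Pi f}_{C^l}=O(\sigma^{-\infty})W\quad\text{for all }l.
\end{equation}

We next estimate $\Theta$ by $f$. Write $(B,h)=e^{-\sigma\phi}\Theta$ and $\tilde f=e^{-\sigma\phi}f$, so that
\begin{equation}\label{decomp}
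\kappa Q=\sum\tilde f_\alpha D^\alpha+[P,B]+hP.
\end{equation}
Since $p(x,e_j)\equiv0$, the conditions \eqref{gauge} give the following triangular system.
\begin{itemize}
\item The coefficient of $D_j^m$ gives $iX_jB_j=\tilde f_{me_j}$, $1\le j\le n$.
\item The coefficient of $D^{\alpha_0}$ expresses $h$ through $\tilde f$ and at most one derivative of $B_1,\ldots,B_n$.
\item The coefficient of $D_1^{m-1}$ expresses $X_1B_0$ through $\tilde f$, $h$ and at most two derivatives of $B_1,\ldots,B_n$.
\end{itemize}
Integration along $X_j$, in the direction in which $\phi$ increases, shows that $\norm{e^{\sigma\phi}z}_{C^l}\le C\sigma^l\norm{e^{\sigma\phi}X_jz}_{C^l}$ for $z$ supported in our compact set. Hence
\begin{equation}\label{gauge_est}
\norm\Theta_{C^{m+1}}+\norm{q_\sigma}_{C^1}\le C\sigma^K\norm f_{C^{m+3}}.
\end{equation}

\step{4}{A point of concentration.}

Fix $s=m+n+4$, and $\beta\in C_c^\infty(\mR^n)$ equal to $1$ on the unit ball. Write $\lambda(\eta)=(\abs\eta^2+\sigma^2)^{1/2}$ and
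\[
\norm f_*=\sup_{x,\eta,\alpha}\lambda(\eta)^{s+\abs\alpha}\Big|\Big[\beta\Big(\frac{D+\eta}{\sqrt{\lambda(\eta)}}\Big)f_\alpha\Big](x)\Big|,\qquad\cN=\norm f_*.
\]
For any $N$ and any function $z$,
\begin{equation}\label{highfreq}
\big\|\beta\big((D+\eta)/\sqrt{\lambda(\eta)}\big)z\big\|_{L^\infty}\le C_N(\sigma/\lambda(\eta))^N\norm z_{C^N}.
\end{equation}
In particular $\cN$ is finite. Choose $\psi\in C_c^\infty(\{\abs\xi<1/2\})$ whose translates by a lattice sum to $1$. For $j$ in the lattice, $\norm{\psi(D-j)f}_{L^\infty}\le C\lambda(j)^{-s}\cN$. Summation gives $\norm f_{C^{m+3}}\le C\cN$. By \eqref{gauge_est},
\begin{equation}\label{control}
W+\norm{q_\sigma}_{C^1}+\norm\Theta_{C^{m+1}}\le C\sigma^K\cN,
\end{equation}
so $\cN>0$. Choose $x_k,\eta_k,\alpha$ at which the supremum is attained up to a factor $2$, and write $\lambda=\lambda(\eta_k)$. We claim that
\begin{equation}\label{conc}
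\log\lambda=o(\Lambda),\qquad x_k\to0.
\end{equation}

By \eqref{sel1} and \eqref{control}, $\norm f_{C^N}\le C_N\sigma^{K_N}e^\Lambda\cN$ for every $N$. Then \eqref{highfreq} gives $\lambda^{N-s-m}\le C_N\sigma^{K_N+N}e^\Lambda$. Since $\log\sigma=o(\Lambda)$ and $N$ is arbitrary, the first claim follows. Together with Lemma \ref{lemma_select} it implies that, for every $c>0$,
\begin{equation}\label{negl}
e^{-c\sigma}+e^{-\Lambda/4}W=O(\lambda^{-\infty})\cN.
\end{equation}

Outside any neighborhood of $0$, all derivatives of $q_\sigma$ are exponentially small in $\sigma$. Let $\kappa_1$ be any cutoff equal to $1$ near $0$. Pseudolocality of $I-\Pi$, \eqref{control} and \eqref{negl} give $\norm{(1-\kappa_1)f}_{C^l}=O(\sigma^{-\infty})\cN$ for all $l$. Thus $\norm{(1-\kappa_1)f}_*=o(\cN)$. At points a fixed distance from $\supp\kappa_1$, the contribution of $\kappa_1f$ to the supremum is $O(\lambda^{-\infty})\norm f_{L^\infty}=o(\cN)$. This proves $x_k\to0$.

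We may now assume that $(\eta_k,\sigma)/\lambda$ converges. Then
\[
\omega_k=\big(\eta_k-i\sigma d\phi(x_k)\big)/\lambda\to\omega\ne0.
\]
From here on $J_\omega$ and $X_\omega$ refer to this limit and to $p(0,\cdot)$.

\step{5}{The rescaled limit.}

Define
\[
F_{k,\alpha}(y)=\cN^{-1}\lambda^{s+\abs\alpha}e^{i\eta_k\cdot y/\sqrt\lambda}f_\alpha(x_k+y/\sqrt\lambda).
\]
If $\abs j\le\sqrt\lambda/2$, then $\lambda(\eta_k-\sqrt\lambda j)\ge\lambda/2$, and the definition of $\cN$ gives $\norm{\psi(D-j)F_k}_{L^\infty}\le C$. For other $j$ we use $\norm{F_k}_{L^\infty}\le C\lambda^{s+m}\le C\abs j^{2s+2m}$. Hence the $F_k$ are bounded by a fixed Schwartz seminorm. Along a subsequence, $F_k\to F$ in $\mathcal S'(\mR^n)$. Since $\max_\alpha\abs{\beta(D)F_{k,\alpha}(0)}\ge1/2$, we have $F\ne0$.

Let $\pi$ be the limit of the principal symbol of $\Pi$ at $(x_k,-\eta_k/\lambda,\sigma/\lambda)$. It is a projection onto $J_\omega$. Apply the transpose of $\Pi$ to wave packets $e^{i\eta_k\cdot(x-x_k)}g(\sqrt\lambda(x-x_k))$, $g\in C_c^\infty$. The symbol expansion shows that the same rescaling of $\Pi f$ converges to $\pi F$ as a distribution. By \eqref{pif}, \eqref{control} and nonstationary phase, this limit is $0$. Thus
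\begin{equation}\label{piF}
F\neq0,\qquad\pi F=0.
\end{equation}
We will reach a contradiction by showing that $F$ takes values in $J_\omega$.

\step{6}{An approximate integral identity.}

Apply Proposition \ref{prop_split} to $p_k=p(x_k,\cdot)$ and $\omega_k$, with $\nu_k=-d\phi(x_k)$ and $\sigma_k=\sigma/\lambda$. Choose
\[
\theta_1=\tfrac\sigma2\phi+\mu\cdot x,\quad\theta_2=\tfrac\sigma2\phi-\mu\cdot x\quad\text{in case (i)},\qquad\theta_1=0,\quad\theta_2=\sigma\phi\quad\text{in case (ii)}.
\]
In case (i), $\mu$ is chosen so that $\lambda\im\zeta_{j,k}=-d\theta_j(x_k)$. Then $\abs\mu\le\eps_0\sigma$, and we may assume that $\mu/\sigma$ converges. In case (ii) the same identity is automatic. In both cases $\theta_1+\theta_2=\sigma\phi$.

By \eqref{conc}, Proposition \ref{prop_quasi} applies. It gives quasimodes $v_1(x;\zeta_1)$ for $P$ and $v_2(x;\zeta_2)$ for $P^t$. We take $v_2$ supported in a small neighborhood of $0$ where $\kappa=1$. Let $v_j'$ be any $\zeta$-derivative of $v_j$ at $\zeta_{j,k}$. We claim that
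\begin{equation}\label{identity}
\int(Qv_1')v_2'\,dx=O(\lambda^{-\infty})\cN.
\end{equation}

By Lemma \ref{lemma_weighted} in case (i), there is a solution of $Pu=0$ in $M'$ with
\[
u=v_1'+e^{\theta_1}R'+e^{-c_0\sigma}R'',\qquad\norm{R'}_{C^{l_0}}+\norm{R''}_{C^{l_0}}=O(\lambda^{-\infty}).
\]
In case (ii) the same holds with $R''=0$, by Proposition \ref{prop_solv}(c). Let $\tilde u$ be as in \eqref{transfer}, and put $w=\tilde u-u$. Then $w$ is supported in $\{\rho\le r\}$ and $\tilde Pw=Qu$. By \eqref{near},
\[
\norm w_{C^{m+1}(U)}\le C\lambda^Ke^{c_0\sigma/2}.
\]

For $t=0$ and $t=\sigma/4$, the weight $\theta_2-t\phi$ is of the form \eqref{weights}. Apply Lemma \ref{lemma_carleman} with this weight to
\[
\tilde P(\kappa w)=\kappa Qu+[\tilde P,\kappa]w.
\]
The commutator is exponentially small by \eqref{far}, and so is the contribution of $R''$ by \eqref{near}. We obtain
\begin{equation}\label{w_est}
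\norm{e^{\theta_2-t\phi}\kappa w}_{H^m}\le C\lambda^K\big(\norm{e^{(\sigma-t)\phi}q}_{C^1}+e^{-c_0\sigma/2}\big).
\end{equation}
Since $Qu=Pw-Qw$,
\[
\int(Qv_1')v_2'=\int w\,P^tv_2'-\int(Qw)v_2'-\int Q(u-v_1')\,v_2'.
\]
The first term on the right is $O(\lambda^{-\infty})(\norm{q_\sigma}_{C^1}+e^{-c_0\sigma/2})$, by \eqref{w_est} with $t=0$ and Proposition \ref{prop_quasi}(d). The third term has the same bound. By \eqref{w_est} with $t=\sigma/4$ and by \eqref{sel2}, the second term is at most
\[
C\lambda^K\norm{e^{\sigma\phi/4}q}_{L^\infty}\norm{e^{\theta_2-\sigma\phi/4}\kappa w}_{H^m}\le C\lambda^K\big(e^{-\Lambda/4}W+e^{-c_0\sigma/2}\big).
\]
Now \eqref{control} and \eqref{negl} give \eqref{identity}.

The gauge term in \eqref{decomp} is also negligible. Indeed,
\[
\int\big(\cG(B,h)v_1'\big)v_2'=\int(Bv_1')P^tv_2'+\int\big((h-B)Pv_1'\big)v_2'=O(\lambda^{-\infty})\norm\Theta_{L^\infty}.
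\]
Therefore
\begin{equation}\label{identity_f}
\sum_\alpha\int f_\alpha\,e^{-\sigma\phi}(D^\alpha v_1')v_2'\,dx=O(\lambda^{-\infty})\cN.
\end{equation}

\step{7}{Passing to the limit.}

Since $dp(\zeta_1)$ and $dp(\zeta_2)$ are independent, the sum map $Z_k\times Z_k\to\mC^n$ is a submersion at $(\zeta_{1,k},\zeta_{2,k})$. Choose holomorphic coordinates $(z,t)\in\mC^n\times\mC^{n-2}$ centered there, converging as $k\to\infty$, in which the sum is $\omega_k+z$. Evaluate $v_1,v_2$ at the point with coordinates $(z/\sqrt\lambda,t)$, for real $z,t$. With $x=x_k+y/\sqrt\lambda$, put
\[
g_{k,\alpha}(y;z,t)=\lambda^{-\abs\alpha}e^{-\sigma\phi(x)-i\eta_k\cdot(x-x_k)}(D^\alpha v_1)(x)\,v_2(x).
\]
By \eqref{identity_f} and the Leibniz rule, every $(z,t)$-derivative of $\sum_\alpha\langle F_{k,\alpha},g_{k,\alpha}\rangle$ at $(0,0)$ tends to $0$.

By Proposition \ref{prop_quasi}(b), the exponent in $g_{k,\alpha}$ is
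\[
iz\cdot y+\tfrac i2\big(H_{1,k}+H_{2,k}+i\tfrac\sigma\lambda\phi''(x_k)\big)y\cdot y+O(\lambda^{-1/2}\abs y^3),
\]
up to terms whose derivatives at $(z,t)=(0,0)$ are $O(\lambda^{-\infty})$. In particular all its derivatives at $(z,t)=(0,0)$ are polynomially bounded in $y$, uniformly in $k$. The real part of the exponent at $(0,0)$ is $-\lambda(G_1+G_2)$, with $G_j$ as in Proposition \ref{prop_quasi}(c). Either one of the sets $S_k$ is a point, or the two curves have independent limiting tangents. So, if $\supp v_2$ was chosen small enough, this real part is at most $C-c\abs y^2$ on the support of $g_{k,\alpha}$.

It follows that each $(z,t)$-derivative of $g_{k,\alpha}$ at $(0,0)$ converges in $\mathcal S(\mR^n)$ to the same derivative of
\[
\zeta(t)^\alpha\,e^{iz\cdot y+\frac i2T(t)y\cdot y}.
\]
Here $t\mapsto\zeta(t)$ is a holomorphic parametrization of $X_\omega$ near $\zeta_1$, the matrix $T(t)$ is holomorphic, and $\im T(0)>0$. Thus the function
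\[
(z,t)\mapsto\Big\langle\sum_\alpha F_\alpha\,\zeta(t)^\alpha,\ e^{iz\cdot y+\frac i2T(t)y\cdot y}\Big\rangle,
\]
which is holomorphic for $z\in\mC^n$ and small $t$, has zero Taylor series at the origin. It therefore vanishes identically. By injectivity of the Fourier transform, $\sum_\alpha F_\alpha\zeta(t)^\alpha=0$ for small $t$. Lemma \ref{lemma_ideal} shows that $F$ takes values in $J_\omega$. Hence $\pi F=F$, which contradicts \eqref{piF}.
\end{proof}

\section{Global determination}\label{sec_global}

\begin{proof}[Proof of Theorem \ref{thm_main}]
Call $(u_1,u_2)\in H^m(M')^2$ a \emph{pair} if $P_ju_j=0$ in $M'$ and $u_1=u_2$ outside $M$. Since $C_{P_1}=C_{P_2}$, every solution of either equation belongs to a pair. The difference $u_2-u_1$ is supported in $M$ and solves $P_2(u_2-u_1)=(P_1-P_2)u_1$. By Proposition \ref{prop_solv}(b), $u_2$ is smooth if $u_1$ is, and the converse holds by symmetry. Let $e_j(x)$ be the functional $(u_1,u_2)\mapsto u_j(x)$ on smooth pairs. We write $e\sim e'$ if $e$ is a nonzero multiple of $e'$.

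\step{1}{Solutions separate points.}

Let $x$ be an interior point of $M'$ with $\rho(x)>0$. There is a glancing covector for $P_1$ at $x$, by (U) or by Step 2 in the proof of Proposition \ref{prop_split}. Along a ray in $\{\rho\geq0\}$, all critical points of $\rho$ are strict minima. So the glancing ray at $x$ lies in $\{\rho>\rho(x)\}$ apart from its starting point. Rays with nearby covectors at $x$ also pass over $x$ only once, and these covectors span. Thus $P_1$ is nonreturning at $x$. Applying Lemma \ref{lemma_ray} to the glancing ray at the point with the larger value of $\rho$, we get for interior points $x,x'$ that
\begin{equation}\label{separate}
e_1(x)\not\sim e_1(x')\quad\text{if $x\ne x'$ and $\max(\rho(x),\rho(x'))>0$}.
\end{equation}
By Lemma \ref{lemma_ray} for $P_2$ and compactness, there is $\eps_1>0$ such that
\begin{equation}\label{separate2}
e_2(y)\not\sim e_2(y')\quad\text{if $y,y'$ are near $M$ and $0<\dist(y,y')<\eps_1$}.
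\end{equation}

\step{2}{The inductive statement.}

For $r\ge0$ let $\Omega_r=(M'\setminus M)\cup\{\rho>r\}$. Consider injective local diffeomorphisms $\Psi:\Omega_r\to M'$ and nonvanishing functions $a,b$ on $\Omega_r$, trivial outside $M$, such that
\begin{equation}\label{induct}
P_1=a(\Psi^*P_2)b,\qquad u_2\circ\Psi=bu_1\ \text{ for all pairs}.
\end{equation}
These exist for large $r$. Take a quadruple $(r,\Psi,a,b)$ that is maximal under extension. We must show that $r=0$. Suppose that $r>0$, and let $x_0\in M$ with $\rho(x_0)=r$.

\step{3}{$\Psi,a,b$ extend smoothly from $\{\rho>r\}$ to $\{\rho\geq r\}$.}

Choose $x_k\to x_0$ with $\rho(x_k)>r$ and $\Psi(x_k)\to y_0$. Then $y_0\in M$. By Lemma \ref{lemma_ray}, the $1$-jets of $u_1$ at $x_0$ fill $\mC^{1+n}$, and so do the $1$-jets of $u_2$ at $y_0$. Hence a generic choice of $n+1$ smooth pairs $(u_1^i,u_2^i)$, from a suitable finite dimensional space, has the following property. One has $u_1^0(x_0)\neq0$ and $u_2^0(y_0)\ne0$, and the maps
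\[
Y_j=\big(\re(u_j^i/u_j^0)\big)_{i=1}^n
\]
are coordinate systems at $x_0$ and at $y_0$, respectively.

By \eqref{induct}, $Y_2\circ\Psi=Y_1$ where both sides are defined. In a small connected half-neighborhood $\{\rho>r\}$ of $x_0$, the set where $\Psi=Y_2^{-1}\circ Y_1$ is therefore open, closed and nonempty. So $\Psi$ extends across $x_0$ as a local diffeomorphism. The function $b=(u_2^0\circ\Psi)/u_1^0$ extends without zeros. The real function $ab$ is the ratio of two principal symbols that do not vanish identically at $x_0$, so it also extends without zeros.

On $\{\rho\ge r\}$ we have $e_2\circ\Psi=be_1$ by continuity. So $\Psi$ is injective there by \eqref{separate}.

If $x_0\in\p M$, then $y_0=x_0$. To see this, let $\gamma$ be the glancing ray at $x_0$. Its image under $\Psi$ is a maximal ray of $P_2$ passing once over $y_0$. Suppose that $y_0\neq x_0$. The image does not pass over $x_0$, since $\Psi(x')=x_0$ would give $e_1(x')\sim e_2(x_0)=e_1(x_0)$ with $x'\neq x_0$. Lemma \ref{lemma_ray} now gives $e_2(y_0)\not\sim e_2(x_0)$. This contradicts $e_2(y_0)\sim e_1(x_0)=e_2(x_0)$.

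\step{4}{The hypothesis of Theorem \ref{thm_local}.}

Extend $\Psi,a,b$ smoothly from $\{\rho\ge r\}$ to a small neighborhood $U$ of $x_0$, with $ab$ real. Denote the extensions by $\tilde\Psi,\tilde a,\tilde b$, and put $\tilde P=\tilde a(\tilde\Psi^*P_2)\tilde b$. Since $\Psi$ is injective and continuous on the compact set $\{\rho\ge r\}$, we may take $U$ so small that $\tilde\Psi$ maps $U\cap\{\rho\le r\}$ into
\[
K_2=M'\setminus\Psi(\{\rho>r\}).
\]

Let $\delta>0$. Choose $\chi\in C^\infty(M')$ that vanishes near $M\cap\{\rho\le r\}$, and equals $1$ near $\p M'$ and near $\{\rho\geq r+\delta\}$. Then $\supp\chi$ is a compact subset of $\Omega_r$. Given a solution $u_1\in C^{l_0}(M')$ and a pair $(u_1,u_2)$, put
\[
z=u_2-(\chi bu_1)\circ\Psi^{-1},
\]
where the last term is extended by zero. This function vanishes near $\p M'$, and
\[
P_2z=-(a^{-1}[P_1,\chi]u_1)\circ\Psi^{-1}.
\]
We may add an element of $N(P_2)$ to $u_2$, since such elements are supported in $M$. By Proposition \ref{prop_solv}(b) we can thus arrange that
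\[
\norm z_{H^{l_0}}\le C_\delta\norm{u_1}_{C^{l_0}(\{\rho\le r+\delta\})}.
\]
The set $K_2\cap\Psi(\Omega_r)$ equals $\{\rho\le r\}\setminus M$, and there $\Psi$ and $b$ are trivial. So the $C^{m+1}$ norm of $u_2$ on $K_2$ has the same bound. Hence $\tilde u=\tilde b^{-1}(u_2\circ\tilde\Psi)$ satisfies \eqref{transfer}.

\step{5}{Continuation.}

By Theorem \ref{thm_local}, the extensions can be chosen so that $\tilde P=P_1$ near $x_0$. For any pair, $w=\tilde b^{-1}(u_2\circ\tilde\Psi)-u_1$ then solves $P_1w=0$ near $x_0$ and vanishes in $\{\rho>r\}$. Apply Lemma \ref{lemma_carleman} to a cutoff of $w$, with the weight $\phi$ of Section \ref{sec_local}, and let $\tau\to\infty$. We get $w=0$ in a neighborhood of $x_0$ that does not depend on the pair. So \eqref{induct} holds in this neighborhood.

Cover $M\cap\{\rho=r\}$ by finitely many such neighborhoods. We take them small, and take those centered in the interior of $M$ to be contained in $M$. On an overlap, two extensions of $\Psi$ take values less than $\eps_1$ apart. By \eqref{induct} and \eqref{separate2} they agree. For the same reason, and since $\Psi(x_0)=x_0$ for $x_0\in\p M$, they agree with the identity outside $M$. The functions $b$ and $a$ are then determined by \eqref{induct}.

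We have extended $(\Psi,a,b)$ to $\Omega_{r'}$ for some $0<r'<r$. The extension of $\Psi$ is injective by \eqref{separate}. If $M\cap\{\rho=r\}$ is empty, the extension is trivial. In either case this contradicts maximality, and so $r=0$.

Since $\Psi$ is injective and is the identity outside $M$, it maps $\Omega$ into $M$. If $\Omega=M$, then each component of $M$ has boundary, because $\rho$ has no critical points. The image $\Psi(M')$ is open, closed and meets every component. Thus $\Psi$ is a diffeomorphism.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_semiglobal}]
In the hyperbolic case choose $\nu\notin\pm\Gamma$ with $p(\nu)\neq0$. Let $\rho=C+\nu\cdot x+\delta\abs x^2$, with $\delta>0$ small and $C$ so large that $\rho>0$ on $M$. Then (H) or (U) holds for $p$ on $M$. For this weight $\{\pre,\pim\}=2\delta\abs{\p_\xi p(\xi+i\tau d\rho)}^2>0$, so the level surfaces are strongly pseudoconvex. All these conditions, and nondegeneracy, persist under $C^1$-small changes of the principal coefficients. Now apply Theorem \ref{thm_main}. The converse is the gauge invariance of $C_P$.
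\end{proof}

\appendix

\section{Additional proofs}

\begin{proof}[Proof of Proposition \ref{prop_generic}]
For nonsingular complex $p$, the schemes $\{p=\p_\omega p=0\}\subset\mathbb P^{n-1}$ are complete intersections. They form a flat proper family over the space of $(p,[\omega])$. The ideal $(p,\p_\omega p)$ is prime exactly when this scheme is integral. Geometric integrality of the fibers is an open condition in flat proper families \cite[Section 12.2]{EGA}. Since $[\omega]$ ranges over a projective space, nondegeneracy is Zariski open in $p$. Real polynomials are Zariski dense, so it remains to find one complex example.

If $m=2$ and $n\ge5$, the restriction of a nonsingular quadratic form to a hyperplane has rank at least $n-2\ge3$. It is therefore irreducible.

Let $m\ge3$. For very general $p$, the Picard group of $\{p=0\}$ is generated by the hyperplane class. This is the Lefschetz theorem if $n\ge5$, and the Noether--Lefschetz theorem if $n=4$ and $m\ge4$ \cite{Vo}. Hence $\mC[\zeta]/(p)$ is factorial. An irreducible form of degree $m-1$ remains irreducible in this ring, so it is prime there. It is thus enough that all $\p_\omega p$ be irreducible.

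For fixed $\omega\neq0$, the map $p\mapsto\p_\omega p$ is onto the forms of degree $m-1$. Among these the reducible ones have codimension
\[
\binom{n+m-3}{m-1}-(n-1),
\]
the largest family being those with a linear factor. In the stated range this exceeds $n-1$, which is the dimension of the set of directions $[\omega]$. So a general $p$ has the required property.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lemma_curv}]
Let $\eta$ be real, tangent to $\Sigma$ at $\xi$, and not parallel to $\xi$. Let $k\ge2$ be the order of vanishing of $p(\xi+t\eta)$ at $t=0$. If $k=\infty$, the punctured plane spanned by $\xi,\eta$ lies in the component $\Sigma$ of the zero set. This is impossible, since $\overline\Gamma$ contains no line.

Fix $\vartheta\in\Gamma$. For $h>0$ the covector $\xi+h\vartheta$ lies in $\Gamma$, so $t\mapsto p(\xi+h\vartheta+t\eta)$ has only real roots. Its small roots are asymptotic to those of $h\p_\vartheta p(\xi)+c't^k$, where $c'\neq0$ and $\p_\vartheta p(\xi)\ne0$. This forces $k=2$.

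Hence the Hessian of $p$ is definite on $T_\xi\Sigma/\mR\xi$, and its radical on the complexified tangent space is $\mC\xi$. If $d\p_\omega p(\xi)$ were a multiple of $dp(\xi)$, then $\omega$ would lie in this radical.
\end{proof}

\begin{thebibliography}{OSSU24}

\bibitem[AFO22]{AFO} S.\ Alexakis, A.\ Feizmohammadi, L.\ Oksanen, {\it Lorentzian Calder\'on problem under curvature bounds}, Invent. Math. {\bf 229} (2022), 87--138.

\bibitem[DKSU09]{DKSU} D.\ Dos Santos Ferreira, C.E.\ Kenig, J.\ Sj\"ostrand, G.\ Uhlmann, {\it On the linearized local Calder\'on problem}, Math. Res. Lett. {\bf 16} (2009), 955--970.

\bibitem[ES26]{ES} N.\ Eptaminitakis, P.\ Stefanov, {\it Scattering rigidity for Hamiltonian systems with an application to Finsler geometry}, arXiv:2603.06877.

\bibitem[Gr66]{EGA} A.\ Grothendieck, {\it \'El\'ements de g\'eom\'etrie alg\'ebrique IV, troisi\`eme partie}, Publ. Math. IH\'ES {\bf 28} (1966).

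\bibitem[HILV23]{HILV} M.V.\ de Hoop, J.\ Ilmavirta, M.\ Lassas, A.\ V\'arilly-Alvarado, {\it Reconstruction of generic anisotropic stiffness tensors from partial data around one polarization}, preprint (2023).

\bibitem[H\"o63]{H63} L.\ H\"ormander, Linear partial differential operators. Springer, 1963.

\bibitem[H\"o85]{H85} L.\ H\"ormander, The analysis of linear partial differential operators I--IV. Springer, 1983--1985.

\bibitem[Is91]{Is} V.\ Isakov, {\it Completeness of products of solutions and some inverse problems for PDE}, J. Diff. Eq. {\bf 92} (1991), 305--316.

\bibitem[KLU14]{KLU} K.\ Krupchyk, M.\ Lassas, G.\ Uhlmann, {\it Inverse boundary value problems for the perturbed polyharmonic operator}, Trans. Amer. Math. Soc. {\bf 366} (2014), 95--112.

\bibitem[LLS20]{LLS} M.\ Lassas, T.\ Liimatainen, M.\ Salo, {\it The Poisson embedding approach to the Calder\'on problem}, Math. Ann. {\bf 377} (2020), 19--67.

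\bibitem[MST23]{MST} M.\ Mazzucchelli, M.\ Salo, L.\ Tzou, {\it A general support theorem for analytic double fibration transforms}, arXiv:2306.05906.

\bibitem[ORS26]{ORS} L.\ Oksanen, Rakesh, M.\ Salo, {\it Semiglobal uniqueness for the Lorentzian Calder\'on problem}, arXiv:2608.13116.

\bibitem[OSSU24]{OSSU} L.\ Oksanen, M.\ Salo, P.\ Stefanov, G.\ Uhlmann, {\it Inverse problems for real principal type operators}, Amer. J. Math. {\bf 146} (2024), 161--240. Numbering refers to the January 2020 version, arXiv:2001.07599.

\bibitem[OS26]{OS} L.\ Oksanen, M.\ Sarkkinen, {\it Counterexamples to the Lorentzian Calder\'on problem}, arXiv:2604.20320.

\bibitem[Op26]{OAI} OpenAI, {\it Smooth anisotropic uniqueness in the Calder\'on problem from one boundary patch}, preprint, September 2026.

\bibitem[Ra82]{Ra} J.\ Ralston, {\it Gaussian beams and the propagation of singularities}, MAA Stud. Math. {\bf 23} (1982), 206--248.

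\bibitem[Sh01]{Sh} M.A.\ Shubin, Pseudodifferential operators and spectral theory, 2nd edition. Springer, 2001.

\bibitem[SU09]{SU} P.\ Stefanov, G.\ Uhlmann, {\it Linearizing non-linear inverse problems and an application to inverse backscattering}, J. Funct. Anal. {\bf 256} (2009), 2842--2866.

\bibitem[SUV21]{SUV} P.\ Stefanov, G.\ Uhlmann, A.\ Vasy, {\it Local and global boundary rigidity and the geodesic X-ray transform in the normal gauge}, Ann. of Math. {\bf 194} (2021), 1--95.

\bibitem[UV16]{UV} G.\ Uhlmann, A.\ Vasy, {\it The inverse problem for the local geodesic ray transform}, Invent. Math. {\bf 205} (2016), 83--120.

\bibitem[Vo03]{Vo} C.\ Voisin, Hodge theory and complex algebraic geometry II. Cambridge University Press, 2003.

\end{thebibliography}

\end{document}
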